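\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{microtype}
\usepackage{parskip}
\usepackage{enumitem}
\usepackage[hidelinks,bookmarksnumbered=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{conventions}{Conventions}
\setlist{itemsep=2pt,topsep=4pt}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
\newcommand{\E}{\mathbb E}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qi}{\mathbb Q(\iota)}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}

\title{Congruent triangles in dense subsets of finite planes}
\author{Claude}
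\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Given a prime $p>3$ and a noncollinear triangle $\Delta$ in $\Fp^2$ with
nonzero squared side lengths, let $F_\Delta(p)$ be the maximum size of a
subset of $\Fp^2$ with no congruent copy of $\Delta$. We prove that
\[
 p^2\exp\bigl(-C\sqrt{\log p}\,\bigr)\le\max_\Delta F_\Delta(p)=o(p^2).
\]
Thus, for large $p$, a set of positive density contains every such
triangle, including the unit equilateral triangle whenever it exists, and no
power saving holds for all triangles. The upper bound comes from an
asymptotic formula: in any subset of the plane, the densities of rotated
copies and of directly similar copies of $\Delta$ differ by $o(1)$.
\end{abstract}

\section{Introduction}
Let $p>3$ be a prime, and equip $\Fp^2$ with the form
$\|(a,b)\|^2=a^2+b^2$. We call a triangle $\Delta=(v_0,v_1,v_2)$
\emph{nondegenerate} if its vertices are not collinear and
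\[
 \|v_i-v_j\|^2\ne0\qquad(i\ne j).
\]
A \emph{congruent copy} of $\Delta$ is its image under an orthogonal map and
a translation, or equivalently a triangle with the same three squared side
lengths. Let $F_\Delta(p)$ be the maximum size of a subset of $\Fp^2$ that
contains no congruent copy of $\Delta$.

Estimating $F_\Delta(p)$ is the planar case of the finite-field simplex
problem, whose study began with Hart and Iosevich~\cite{hi}.
Parshall~\cite{parshall} showed that dense subsets of $\Fp^d$ contain every
nondegenerate $k$-simplex when $d>k$, and Lyall, Magyar, and
Parshall~\cite{lmp} treated further spherical configurations in higher
dimensions. For triangles, these results require $d\ge3$.

The known density theorems in the plane produce many triangles, but not a
prescribed one. Covert, Hart, Iosevich, and Uriarte-Tuero~\cite{chiu} proved
that a set $E$ of positive density determines a positive proportion of all
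congruence classes. They also observed that it may miss a collinear triple.
The size hypothesis was later weakened to $|E|\gg p^{7/4}$ for
$p\equiv3\pmod4$ in~\cite{bip}, and to $|E|\gg p^{8/5}$ in~\cite{bhipr}. For
prescribed triangles, Shkredov~\cite{shkredov} obtained monochromatic copies
in two-colorings of $\Fp^2$, for large $p\equiv3\pmod4$ and non-equilateral
$\Delta$.

Recently, Cheong, Pham, and Quang-Ham~\cite{cpq} studied sets that avoid
equilateral triangles of \emph{all} nonzero side lengths. For
$p\equiv\pm1\pmod{12}$, the primes for which these triangles exist, they
constructed large examples from cap sets and derived the bound $o(p^2)$ from
the corners theorem. That argument gives no control over the side length.
They asked how large a set can be if it avoids only the unit equilateral
triangle, or any other single nondegenerate triangle. They also left open
whether a condition $|E|\ge Cp^{2-\varepsilon}$ forces every such triangle.

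\subsection{Main results}
Our main result is that positive density suffices for every nondegenerate
triangle.

\begin{theorem}\label{thm:density}
For every $\alpha>0$ there are $c(\alpha)>0$ and $p_0(\alpha)$ with the
following property. If $p\ge p_0(\alpha)$ is prime and $E\subseteq\Fp^2$
satisfies $|E|\ge\alpha p^2$, then $E$ contains at least $c(\alpha)p^3$
congruent copies of every nondegenerate triangle. In particular,
$F_\Delta(p)=o(p^2)$ uniformly in $\Delta$.
\end{theorem}

The whole plane contains $O(p^3)$ copies of $\Delta$, so the count has the
correct order.

\begin{corollary}
As $p\to\infty$ through primes $p\equiv\pm1\pmod{12}$, a subset of $\Fp^2$
with no unit equilateral triangle has $o(p^2)$ points. Also, if $p$ is any
prime that is large in terms of $m$, then in every $m$-coloring of $\Fp^2$
some color class contains a congruent copy of every nondegenerate triangle.
\end{corollary}

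The next theorem shows that, in contrast with dimensions $d\ge3$, no
exponent $2-\varepsilon$ works for all triangles.

\begin{theorem}\label{thm:lower}
There is an absolute constant $C$ such that, for every prime $p>3$, some
nondegenerate triangle satisfies
$F_\Delta(p)\ge p^2\exp(-C\sqrt{\log p}\,)$.
\end{theorem}

We deduce Theorem~\ref{thm:density} from an asymptotic formula. Identify
$\Fp^2$ with the ring $G=\Fp[\iota]=\Fp[X]/(X^2+1)$, so that
$\|z\|^2=z\bar z$. Multiplication by an element of
$S=\{t\in G:t\bar t=1\}$ is a rotation. For $f_0,f_1,f_2:G\to\mathbb C$, put
\[
 \Lambda(f_0,f_1,f_2)=\E_{x\in G,\,t\in S}\prod_{i=0}^2f_i(x+v_it),\qquad
 \Lambda^*(f_0,f_1,f_2)=\E_{x,\,t\in G}\prod_{i=0}^2f_i(x+v_it).
\]
The first form averages over about $p^3$ rotated copies of $\Delta$, and the
second over $p^4$ directly similar copies.

\begin{theorem}\label{thm:count}
As $p\to\infty$, we have
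$\Lambda(f_0,f_1,f_2)=\Lambda^*(f_0,f_1,f_2)+o(1)$, uniformly over
nondegenerate triangles and functions with $|f_i|\le1$.
\end{theorem}

The key step is to control $\Lambda$ by a Gowers uniformity norm.

\begin{proposition}\label{prop:key}
For every $\varepsilon>0$ there are $k$, $p_0$, and $\delta>0$ such that the
following holds. If $p\ge p_0$, the triangle $\Delta$ is nondegenerate,
$|f_i|\le1$, and $\min_i\|f_i\|_{U^k}\le\delta$, then
\[
 \E_{t\in S}\Bigl|\E_{x\in G}\prod_{i=0}^2f_i(x+v_it)\Bigr|\le\varepsilon.
\]
\end{proposition}

We treat this as a problem about threefold mixing. The basic obstruction, as
in Ledrappier's example~\cite{ledrappier}, is an exact relation
$\phi_0\phi_1\phi_2=1$ among pairwise independent variables. We first show
that, after a suitable conditioning, every threefold correlation comes from
such relations. The conditioning is modeled on the extensions of
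Austin~\cite{austin} and Host~\cite{host-magic}, and the main argument is of
Eckmann--Hilton type. The relations lead to equations $1+a+b=0$ in a field,
as in the work of Schmidt and Ward~\cite{sw}. We rule these out using the
rational points of the unit circle. Rational rotations are used again to pass
from Proposition~\ref{prop:key} to Theorem~\ref{thm:count}, through a counting
argument inspired by Host's proof~\cite{host-normal} of Rudolph's
theorem~\cite{rudolph}.

The principle that threefold correlations have an abelian source appears, for
product spaces, in the work of Bhangale, Khot, Liu, and Minzer~\cite{bklm}.
The passage from pairwise to threefold independence is also the subject of
Rokhlin's problem. A solution was recently announced in~\cite{openai}, where,
as we understand it, arrays of couplings also play a role. We use no results
from these two works.

Our proof gives no rate of decay in Theorem~\ref{thm:density}. The triangles
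in Theorem~\ref{thm:lower} are not equilateral, and we do not decide whether a
power saving holds in the equilateral case.

\textbf{Notation.} The symbol $\E$ denotes an average or an expectation, and
$e_p(a)=e^{2\pi\sqrt{-1}\,a/p}$. We set
$\partial_hf(x)=f(x)\overline{f(x+h)}$ and
$\partial^kf(x,h_1,\dots,h_k)=\partial_{h_1}\cdots\partial_{h_k}f(x)$, so that
$\|f\|_{U^k}^{2^k}=\E\,\partial^kf$. A function is \emph{unimodular} if its
absolute value is $1$. The notation $A\ll B$ means $A=O(B)$.

\section{Proof of the key proposition}\label{sec:key}
We first pass to an ultraproduct and attach a random variable to each point
of the plane. We then describe the joint law of the three variables on a
triangle, and finally prove that they are independent.

\subsection{Finite-field geometry and ultraproducts}
We have $|S|=p\pm1$, and the orthogonal maps are $z\mapsto tz$ and
$z\mapsto t\bar z$ with $t\in S$. An element of $G$ is a unit exactly when its
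squared length is nonzero. After shifting $x$ and composing the $f_i$ with
multiplication by $v_1-v_0$, we may therefore assume that
\[
 (v_0,v_1,v_2)=(0,1,\lambda),\qquad
 \lambda,\ \lambda-1\in G^\times,\qquad \lambda\notin\Fp.
\]
A line meets $S$ in at most two points. Since the condition
$\|h-ut\|^2=\|u'\|^2$ is linear in $t\in S$, it follows that
\begin{equation}\label{eq:two}
 \#\{(t,s)\in S^2:ut+u's=h\}\le2\qquad(u,u'\in G^\times,\ h\ne0).
\end{equation}
Weil's bound for curves~\cite{bombieri} gives
\begin{equation}\label{eq:weil}
 \E_{t\in S}\,e_p(P(t))\ll p^{-1/2}
\end{equation}
for each polynomial $P$ of degree at most two that is not of the form
$a\|t\|^2+b$.

\begin{conventions}
Fix a sequence of primes tending to infinity, a value of $\lambda$ for each,
and a nonprincipal ultrafilter. Until the end of
Section~\ref{sec:count}, the letters $G,S,\lambda$ refer to the ultraproduct.
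Every ultraproduct of finite sets carries its Loeb probability measure. We use
two standard facts; see~\cite{es}. First, a bounded measurable function agrees
almost everywhere with an ultralimit of bounded functions. Second, the Loeb
measure on a product extends the product measure and satisfies Fubini's
theorem. The ring $G$ is now an algebra over the Gaussian field $\Qi$, and $S$
contains the countable group
\[
 T=\{r\in\Qi:r\bar r=1\}.
\]
\end{conventions}

By taking the ultralimit of a sequence of counterexamples, we see that
Proposition~\ref{prop:key} follows from this statement about bounded
measurable functions:
\begin{equation}\label{eq:key}
 \text{if some $f_i$ has $\|f_i\|_{U^k}=0$ for all $k$, then}\quad
 \E_{t\in S}\Bigl|\E_x\prod_jf_j(x+v_jt)\Bigr|=0.
\end{equation}

\subsection{Conditional independence}
Let $x\in G$ and $t,s\in S$ be uniform. Introduce further uniform variables
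$g_1,g_2,\dots$, where $g_n$ ranges over $G$, $S$, $\lambda S$, or
$(\lambda-1)S$ according to the residue of $n$ modulo $4$. Formally,
$g=(g_n)$ ranges over the ultraproduct of the products of the first $p$ of
these sets. We consider only those functions that are limits in measure of
functions involving finitely many $g_n$.

Call a function \emph{$n$-invariant} if it depends on the pair $(x,g_n)$ only
through $x-g_n$. It may depend arbitrarily on finitely many other $g_m$ and on
any parameters that are present, such as $t$ and $s$. Let $\cZ$ be the
$\sigma$-algebra generated by the $n$-invariant functions for all $n$. It has
the following properties.
\begin{enumerate}[label=\textup{(Z\arabic*)}]
\item Functions of the parameters are $\cZ$-measurable. The substitutions
$x\mapsto x+ut+u's$, $t\mapsto rt$, and $s\mapsto rs$, where $u,u'\in G$ and
$r\in T$, preserve $\cZ$.
\item Adding a parameter on which $F$ does not depend leaves $\E(F\mid\cZ)$
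unchanged. This follows by fixing the parameter in a test function.
\end{enumerate}
For $I\subseteq\{0,1,2\}$, let $\cB_I$ be generated by $\cZ$ and the functions
of $(x+v_it,g)$ with $i\in I$. When $s$ is present, these functions may also
depend on $s$. In the next lemma we display only the first argument of each
function.

\begin{lemma}\label{lem:indep}
The following hold for bounded functions.
\begin{enumerate}
\item If $f:G\to\mathbb C$ has $\|f\|_{U^k}=0$ for all $k$, then
$\E(f(x)\mid\cZ)=0$.
\item If $F,F'$ are functions of $(x,g,t)$ and $j\ne k$, then
\[
 \E\bigl(F(x+v_js)F'(x+v_ks)\mid\cB_I\bigr)
 =\E(F\mid\cB_I)(x+v_js)\;\E(F'\mid\cB_I)(x+v_ks),
\]
where the conditional expectations on the right are taken without the
parameter $s$.
\item If $F_k$ are functions of $(x,g)$, indexed by finitely many integers
$k$, then
\[
 \E\Bigl(\prod_kF_k\bigl(x+k(t+s)\bigr)\Bigm|\cZ\Bigr)
 =\prod_k\E(F_k\mid\cZ)\bigl(x+k(t+s)\bigr).
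\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i): For $m\le n$, let $z_m$ be $m$-invariant with $|z_m|\le1$. After the
substitution $x=x'+g_1+\dots+g_n$, the function $z_m$ no longer depends on
$g_m$. Applying Cauchy--Schwarz $n$ times and then~\eqref{eq:two}, we obtain
\[
 |\E\,fz_1\cdots z_n|^{2^n}
 \le\E_{g,g'}\E_x\,\partial_{g_1-g_1'}\cdots\partial_{g_n-g_n'}f
 \le2^n\,\E_{h\in G^n}|\E_x\,\partial^nf|
 \le2^n\|f\|_{U^{n+1}}^{2^n}=0.
\]

(ii): Shifts of $x$ by multiples of $s$ preserve $\cB_I$, so the right side is
$\cB_I$-measurable. By bilinearity and such a shift, it suffices to prove that
\[
 \E\,F(x)F'(x-us)\,b=0
\]
when $\E(F\mid\cB_I)=0$, $u=\pm(v_j-v_k)$, and $b$ is a finite product of
generators of $\cB_I$. We may assume that $F'$ and these generators are
bounded by $1$ and involve finitely many $g_m$. Choose $F_\varepsilon$
involving finitely many $g_m$ with $\|F-F_\varepsilon\|_1\le\varepsilon$.
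Replace $F$ by $F_\varepsilon$, take an unused index $n$ for which $g_n$
ranges over $uS$, and rename $us$ as $g_n$. Now $F'(x-g_n)$ is $n$-invariant,
and each generator in $b$ has become a generator of the same kind without the
parameter $s$. Their product is therefore orthogonal to $F$. Hence the
original average has absolute value at most $2\varepsilon$.

(iii): By (Z1), it suffices to show that the product is orthogonal to every
finite product $z$ of invariant functions when $\E(F_0\mid\cZ)=0$. We may
assume that the other $F_k$ involve finitely many $g_m$. By~\eqref{eq:two},
outside a null set $S^2$ splits into two pieces on which $(t,s)\mapsto t+s$ is
injective and measure preserving. On each piece we may thus replace $(t,s)$
by the parameter $h=t+s$, and then extend $z$ by zero to all $h\in G$. For
$k\ne0$ choose distinct unused indices $n_k$ with $g_{n_k}\in G$, and
substitute
\[
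 h\longmapsto h-\sum_{k\ne0}g_{n_k}/k.
\]
Then $F_k(x+kh)$ becomes $n_k$-invariant, while $z$ remains $\cZ$-measurable.
The average vanishes by (Z2).
\end{proof}

We now express the lemma in terms of conditional laws. Assume $|f_i|\le1$.
Choose a sequence $\mathbf F$ of $1$-bounded functions of $(x,g)$ that
includes $f_0,f_1,f_2$, and regard it as a map to a countable product of
discs. We require that, for every $I$ and every continuous function $\varphi$
of the triple $(\mathbf F(x+v_it))_{i=0}^2$, the function
$\E(\varphi\mid\cB_I)$ be measurable with respect to $\cZ$ and the variables
$\mathbf F(x+v_it)$, $i\in I$. This can be arranged because each such
conditional expectation involves only countably many generators. We adjoin
them for a countable dense set of $\varphi$, and repeat countably many times.

Let $\mu_{x,t,s}$ be the conditional law, given $\cZ$, of the countable family
\[
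 \mathbf F(x+ut+u's),\qquad u,u'\in\Qi+\Qi\lambda.
\]
We call its coordinates the \emph{labels} at the \emph{sites} $x+ut+u's$.
Similarly, let $\mu_x$ and $\mu_{x,t}$ be the conditional laws of
$\mathbf F(x)$ and of $(\mathbf F(x+v_it))_i$. All these laws also depend on
$g$. By (Z1) and (Z2), they are almost everywhere consistent: under
$\mu_{x,t,s}$, the label at a site $w$ has law $\mu_w$, and for $r\in T$ the
labels on the triangles $(w+v_irt)_i$ and $(w+v_irs)_i$ have laws $\mu_{w,rt}$
and $\mu_{w,rs}$.

Place the label at $x+v_it+v_js$ in row $i$ and column $j$ of a $3\times3$
array. Let $E_I$ denote conditional expectation, under $\mu_{x,t,s}$, onto the
rows indexed by $I$. Applying Lemma~\ref{lem:indep} to countably many
continuous functions shows that almost every $\mu_{x,t,s}$ has two properties.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item If $F$ is an $L^2$ function of one column, then $E_IF$ depends only on
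the entries of that column in the rows $I$. If $F'$ is an $L^2$ function of
another column, then $E_I(FF')=E_IF\cdot E_IF'$. The same statements hold with
rows and columns exchanged.
\item For each site $w$ and each $r\in T$, the labels at $w+kr(t+s)$,
$k\in\Z$, are jointly independent.
\end{enumerate}
Taking $I=\emptyset$ in (A), we see that any two columns are independent, as
are any two rows. In particular, the labels on a triangle are pairwise
independent.

\subsection{From correlations to exact relations}
Consider three pairwise independent labels, with $L^2$ spaces $H_0,H_1,H_2$.
Let $\{i,j,k\}=\{0,1,2\}$, and write $E_i$ and $E_{jk}$ for the conditional
expectations onto one and two labels. On $H_i$ define the positive contraction
\[
 P_i=E_iE_{jk}.
\]
Then $P_ia=0$ exactly when $\E(abc)=0$ for all $b\in H_j$ and $c\in H_k$. Also,
$P_ia=a$ exactly when $a$ is a function of the other two labels, that is,
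$a\in H_j\otimes H_k$.

A \emph{transfer operator} on $H_i$ is an operator
\[
 a\longmapsto E_i\bigl(u\,E_j(u'a)\bigr),\qquad u,u'\in H_k.
\]
The map $a\mapsto E_j(u'a)$ has kernel $E_{ij}u'\in H_i\otimes H_j$, so it is
Hilbert--Schmidt. Hence a transfer operator is compact, with norm at most
$\|u\|_2\|u'\|_2$. Its adjoint is again a transfer operator.

For a site $x$, the triangle with law $\mu_{x-v_it,t}$ has its $i$-th vertex
at $x$. We call it the \emph{$(t,i)$-triangle at $x$}, and write $P_i(t)$ for
its operator $P_i$ on the separable space $L^2(\mu_x)$.

\begin{lemma}\label{lem:operators}
For almost every $(x,g)$ there is a set $S'\subseteq S$ of full measure such
that the following hold.
\begin{enumerate}
\item The operator $P_i(t)$ is a projection for all $t\in S'$ and all $i$.
\item The transfer operators on $L^2(\mu_x)$ of all the $(t,i)$-triangles at
$x$ with $t\in S'$ commute with each other.
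\end{enumerate}
\end{lemma}

\begin{proof}
We use the following observation twice. Let $X$ be a measurable map from $S$
to a separable metric space. If a closed condition on $(X(t),X(s))$ holds for
almost every $(t,s)$, then it holds whenever $X(t)$ and $X(s)$ lie in the
support of the law of $X$. In particular, it holds for all $t,s$ in a set of
full measure, including $t=s$. The same is true for triples. We apply this to
contractions with the strong topology and to compact operators with the norm
topology. For transfer operators, it suffices to take $u,u'$ from a countable
dense set of continuous functions.

(i): Work in an array satisfying (A). If $F_j$ is an $L^2$ function of column
$j$, then $\E(E_IF_0\cdot F_1F_2)=\E(E_IF_0\cdot E_IF_1\cdot E_IF_2)$. The
right side is symmetric, so
\begin{equation}\label{eq:move}
 \E(E_IF_0\cdot F_1\cdot F_2)=\E(F_0\cdot E_IF_1\cdot F_2)
 =\E(F_0\cdot F_1\cdot E_IF_2).
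\end{equation}
Let $H_{ij}$ be the $L^2$ space of entry $(i,j)$. Write $P$ and $Q$ for the
positive contractions on it defined by its column and its row, respectively.
Take $a\in H_{00}$, $b\in H_{01}$, and $c\in H_{02}$. Since
$\E(Pa\cdot bc)=\E(E_{12}a\cdot bc)$, equation~\eqref{eq:move} gives
\begin{equation}\label{eq:central}
 \E(Pa\cdot b\cdot c)=\E(a\cdot Pb\cdot c)=\E(a\cdot b\cdot Pc).
\end{equation}
As $E_0c=c$, it also gives
\[
 \E(P^2a\cdot bc)=\E(E_{12}E_0E_{12}a\cdot b\cdot c)
 =\E(E_{12}a\cdot E_{12}b\cdot E_0c)=\E(Pa\cdot bc).
\]
Thus, $Q(P-P^2)=0$. Property (A) is unchanged by permuting rows, permuting
columns, or transposing, so these identities hold at every entry and in both
directions. Consequently, $P_i(s)(P_i(t)-P_i(t)^2)=0$ for almost every
$(t,s)$. By the observation, $P_i(t)^2=P_i(t)^3$ for almost every $t$. A
positive operator with this property is a projection.

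(ii): Let $Aa=E_0(u\,E_1(u'a))$, with $u,u'\in H_{20}$, be a transfer operator
of column $0$. We claim that there are bounded operators $N,N'$ such that, for
all $a,b,c$ as above,
\begin{equation}\label{eq:transfer}
 \E(Aa\cdot b\cdot c)=\E(a\cdot b\cdot Nc)=\E(a\cdot N'b\cdot c).
\end{equation}
By (i), $Q$ is a projection, so replacing $A$ by $QA$ does not change the left
side. By the transpose of~\eqref{eq:central}, $QA$ is the transfer operator
defined by $Qu$ and $Qu'$. We may therefore assume that
$u,u'\in H_{21}\otimes H_{22}$. Choose an orthonormal basis $(e_m)$ of
$H_{21}$ consisting of bounded real functions, and write $u=\sum e_mu_m$ and
$u'=\sum e_mu_m'$ with $u_m,u'_m\in H_{22}$. Then
\begin{align*}
 \E(Aa\cdot bc)
 &=\sum_m\E\bigl(E_1(u'a)\cdot e_mb\cdot u_mc\bigr)
 =\sum_m\E\bigl(u'a\cdot e_mb\cdot E_1(u_mc)\bigr)\\
 &=\sum_m\sum_l\E\bigl(a\cdot e_le_mb\cdot u_l'E_1(u_mc)\bigr)
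 =\sum_m\E\bigl(a\cdot b\cdot E_0(u_m'E_1(u_mc))\bigr).
\end{align*}
The expansions converge because distinct rows are independent. The second
equality is~\eqref{eq:move}. For the last one, we condition on row $0$, using
(A) and $E_0(e_le_mb)=\delta_{lm}b$. The final sum defines an operator $N$ of
norm at most $\sum_m\|u_m\|_2\|u_m'\|_2\le\|u\|_2\|u'\|_2$. Exchanging columns
$1$ and $2$ gives $N'$, which proves the claim.

Now let $A_1$ and $A_2$ be transfer operators of the $(t,i)$-triangle and the
$(t',i')$-triangle at $x$. For almost every $(t,t',s)$, both
satisfy~\eqref{eq:transfer} on each $(s,j)$-triangle at $x$. On that triangle,
\[
 \E(A_1A_2a\cdot bc)=\E(a\cdot N_2'b\cdot N_1c)=\E(A_2A_1a\cdot bc).
\]
Hence $P_j(s)[A_1,A_2]=0$. By the observation, for $t,t'$ in a set of full
measure we may take $(s,j)=(t,i)$ and $(s,j)=(t',i')$. The range of the
commutator is then orthogonal to the ranges of $P_i(t)$ and $P_{i'}(t')$. It
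also lies in their sum, so the commutator vanishes.
\end{proof}

A \emph{relation} on a triangle is a triple of unimodular functions
$\phi_i\in H_i$ whose product is constant. We regard each $\phi_i$ as defined
up to a constant factor. By pairwise independence, any member of a relation
determines the other two, and if one member is constant, so are the others.

\begin{lemma}\label{lem:relations}
The following hold almost everywhere.
\begin{enumerate}
\item If a triangle has no nonconstant relation, then its labels are jointly
independent.
\item Only countably many elements of $L^2(\mu_x)$, up to constant factors,
belong to relations on the $(t,i)$-triangles at $x$ with $t\in S'$.
\item If a function of one entry of the array belongs to a relation on its
row and to a relation on its column, then it extends to an array
$\phi_{ij}\in H_{ij}$ in which every row and every column is a relation.
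\end{enumerate}
\end{lemma}

\begin{proof}
(i): The transfer operators on $H_0$ form a commuting family of compact
operators that is closed under adjoints. Hence the range of $P_0$ has an
orthonormal basis $(a_k)$ of common eigenvectors. Let $V_k$ be the closure of
$\{E_1(ca_k):c\in H_2\}$. It lies in the range of $P_1$. Moreover,
$V_k\perp V_l$ for $k\ne l$, since
\[
 \langle E_1(ca_k),E_1(c'a_l)\rangle
 =\bigl\langle E_0\bigl(\overline{c'}E_1(ca_k)\bigr),a_l\bigr\rangle=0.
\]
As $a_k\in H_1\otimes H_2$, we have $a_k\in V_k\otimes H_2$. Let $\sigma bc$
be a term in the singular value decomposition of $a_k$, where $\sigma>0$,
$b\in V_k$, and $\|b\|_2=\|c\|_2=1$. For $c'\in H_2$, the function $E_0(bc')$
lies in the range of $P_0$, so
\[
 E_0(bc')=\sum_l\langle bc',a_l\rangle a_l=\sigma\langle c',c\rangle a_k.
\]
This says that $E_{02}b=\sigma a_k\bar c$. But $E_{02}b=b$, so $\sigma=1$.
Therefore, $a_k=bc$ and $b=a_k\bar c=b|c|^2$. Independence of $b$ and $c$ gives
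$|c|=1$. The independent variables $|a_k|$ and $|b|$ are then equal, so both
are $1$. Thus, $(a_k,\bar b,\bar c)$ is a relation. If all relations are
constant, the range of $P_0$ consists of constants, and the labels are jointly
independent.

(ii): For a relation $(\phi_0,\phi_1,\phi_2)$, the transfer operator
$a\mapsto E_0(\bar\phi_2E_1(\phi_2a))$ is the orthogonal projection onto
$\mathbb C\phi_0$. These projections commute by Lemma~\ref{lem:operators}, so
any two of the lines in question are equal or orthogonal.

(iii): We may assume that the entry is $(0,0)$ and that
$\phi_{00}\phi_{01}\phi_{02}=\phi_{00}\phi_{10}\phi_{20}=1$. Since
$P\phi_{00}=\phi_{00}$, equation~\eqref{eq:central} gives
$P\phi_{0j}=\phi_{0j}$. Thus, $\phi_{0j}\in H_{1j}\otimes H_{2j}$ for $j=1,2$.
Likewise, $\phi_{i0}\in H_{i1}\otimes H_{i2}$ for $i=1,2$. The four entries
with $i,j\in\{1,2\}$ are jointly independent. Fixing the two in one column in
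the identity $\phi_{01}\phi_{02}=\phi_{10}\phi_{20}$, we find unimodular
$\phi_{ij}\in H_{ij}$ with $\phi_{0j}\phi_{1j}\phi_{2j}=1$ for $j=1,2$. The
products along rows $1$ and $2$ are now independent and mutually inverse, so
both are constant.
\end{proof}

\subsection{Commuting maps}
Suppose that~\eqref{eq:key} fails. By (Z1),
$\E(\prod_if_i(x+v_it)\mid\cZ)\ne0$, whereas one factor has conditional
expectation zero by Lemma~\ref{lem:indep}(i). By
Lemma~\ref{lem:relations}(i), the law $\mu_{x,t}$ has a nonconstant relation
for a set of $(x,g,t)$ of positive measure. Fix a value of $g$ for which this
holds on a set of $(x,t)$ of positive measure, and for which all preceding
almost-everywhere statements remain valid.

Call a nonconstant $\phi\in L^2(\mu_x)$ \emph{$(t,i)$-active} if it belongs to
a relation on the $(t,i)$-triangle at $x$. For $j\ne i$, let $A_t^{ij}\phi$ be
the $j$-th member of this relation, which lives at $x+(v_j-v_i)t$. Let
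$\Phi_x$ consist of the functions, up to constant factors, that are active for
a set of $t$ of positive measure. By Lemma~\ref{lem:relations}(ii), $\Phi_x$
is countable, and for almost every $t$ it contains every $(t,i)$-active
function.

Membership in $\Phi_x$ is a Borel condition on $\phi$, on $\mu_x$, and on the
distributions of the three maps $t\mapsto\mu_{x-v_it,t}$. The Lusin--Novikov
theorem~\cite[Theorem~18.10]{kechris} therefore enumerates $\Phi_x$ measurably
in $x$. We thus identify $\Phi=\bigsqcup_x\Phi_x$ with a measurable subset of
$G\times\mathbb N$. It has positive measure for the product $m$ of Loeb measure
and counting measure. The maps $A_t^{ij}$ are jointly measurable in $\phi$ and
$t$. They are partial bijections lying over translations of $G$, so they
preserve $m$.

Lemma~\ref{lem:relations}(iii) gives the following for almost every
$(\phi,t,s)$ such that $\phi$ is $(s,k)$-active.
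\begin{enumerate}[label=\textup{(\Alph*)},start=3]
\item The function $\phi$ is $(t,i)$-active if and only if $A_s^{kl}\phi$ is.
In that case, $A_t^{ij}A_s^{kl}\phi=A_s^{kl}A_t^{ij}\phi$.
\end{enumerate}
We will need commutativity for the pairs $(t,rt)$ with $r\in T$, which form a
null set. The next lemma provides it.

\begin{lemma}\label{lem:commute}
There are sets $O\subseteq\Phi$ and $\Omega\subseteq S$ of positive measure
such that, modulo null subsets of $O$, the maps $A_t=A_t^{01}$ and
$B_t=A_t^{02}$ with $t\in\Omega$ are bijections of $O$, and every two of them
commute.
\end{lemma}

\begin{proof}
Call a measurable subset of $\Phi$ \emph{invariant} if, for almost every $s$,
each $A_s^{kl}$ maps it into itself wherever defined, modulo null sets. These
sets form a $\sigma$-algebra. We first find an atom.

Let $m_\phi$ be the sum, over all choices of indices, of the distributions of
$A_s^{kl}A_t^{ij}\phi$, with $(t,s)$ restricted to the set where this is
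defined. For almost every $\phi$ we have $m_\phi\ne0$, and~\eqref{eq:two} gives
$m_\phi\le Cm$. Choose $n$ and $\varepsilon>0$ such that
\[
 Y=\{\phi:m_\phi(G\times\{1,\dots,n\})\ge\varepsilon\}
\]
has positive measure. An invariant set carries $m_\phi$ for almost all of its
points $\phi$. If it meets $Y$ in positive measure, it therefore meets
$G\times\{1,\dots,n\}$ in measure at least $\varepsilon/C$. Only boundedly many
such sets can be disjoint. Hence some $Y'\subseteq Y$ of positive measure is
not split by any invariant set. The smallest invariant set $O$ containing
$Y'$, modulo null sets, is an atom.

By (C), for almost every $t$ the set of $(t,i)$-active functions is invariant.
It thus contains $O$ or is disjoint from it. The alternative does not depend
on $i$, because the maps $A_t^{ij}$ preserve $O$. Let $\Omega_0$ be the set of
$t$ for which the first alternative holds. It has positive measure by the
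definition of $\Phi$.

Let $\mathcal C$ be the group of measure-preserving bijections of $O$, modulo
null sets, that commute with $A_s$ and $B_s$ for almost every $s\in\Omega_0$.
By (C), after removing a null set from $\Omega_0$, we have
$A_t,B_t\in\mathcal C$ for all $t\in\Omega_0$. The fixed set of an element of
$\mathcal C$ is invariant, so distinct elements of $\mathcal C$ differ almost
everywhere. Let $\mathcal C_0$ be the subgroup lying over the identity of $G$.
The graphs of its elements are essentially disjoint sets of positive measure
in $G\times\mathbb N^2$. Hence $\mathcal C_0$ is countable, and the set
$\Omega$ of those $t\in\Omega_0$ for which $A_t$ and $B_t$ commute with all of
$\mathcal C_0$ has full measure in $\Omega_0$.

Fix $t\in\Omega$. The centralizer of $\{A_t,B_t\}$ in $\mathcal C$ contains
$A_sA_{s'}$ for all $s,s'$ in a set of positive measure. By~\eqref{eq:two}, the
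translations over which its elements lie form a subgroup of $G$ containing a
set of positive measure. This subgroup has finite index, so it equals the
divisible group $G$. The centralizer also contains $\mathcal C_0$. It therefore
contains every element of $\mathcal C$ that lies over a translation, and in
particular $A_{t'}$ and $B_{t'}$ for all $t'\in\Omega$.
\end{proof}

\subsection{Rational points on the circle}
Any three elements of $T$ satisfy an integer linear relation. The following
lemma makes use of this.

\begin{lemma}\label{lem:trinomial}
There is an absolute constant $C_0$ with the following property. Let $L\ge2$,
and let $U\subseteq T$ be a set of more than $C_0\log L$ points at mutual
Euclidean distances at least $1/L$. Let $K_0\subseteq K$ be fields. Suppose
that $a_r,b_r\in K^\times$ satisfy $1+a_r+b_r=0$ for $r\in U$, and that, for
integers $n_r$,
\[
 \sum_{r\in U}n_rr=0\quad\Longrightarrow\quad
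 \prod_ra_r^{n_r}\in K_0\ \text{ and }\ \prod_rb_r^{n_r}\in K_0.
\]
Then every $a_r$ is algebraic over $K_0$.
\end{lemma}

\begin{proof}
We may assume that $K$ is generated over $K_0$ by the $a_r$. If one of them is
transcendental, there is a real valuation $\nu$ of $K$, trivial on $K_0$, that
does not vanish on it. By hypothesis, there are real linear forms
$\alpha,\beta$ on $\mathbb C$ with $\nu(a_r)=\alpha(r)$ and
$\nu(b_r)=\beta(r)$. The equation $1+a_r+b_r=0$ forces one of $\alpha$,
$\beta$, $\alpha-\beta$ to vanish at $r$. A nonzero linear form has two zeros
on the circle. Since we may assume $|U|\ge7$, one of the three forms is
identically zero. The hypotheses are preserved when $(a_r,b_r)$ is replaced by
$(b_r,a_r)$ or by $(b_r/a_r,1/a_r)$. We may thus assume that $\alpha=0$ and
$\beta\ne0$.

Now $\beta(r)\ge0$ on $U$, and after discarding at most two points we have
$\beta(r)>0$. Take three distinct points $r_1,r_2,r_3$ and a nontrivial integer
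relation $\sum n_jr_j=0$. Since $1+b_r=-a_r$, the product
$\prod_j(1+b_{r_j})^{n_j}$ lies in $K_0$. Its difference from $1$ has positive
valuation, so the product equals $1$. Hence two of the values
$\nu((1+b_{r_j})^{n_j}-1)$ with $n_j\ne0$ coincide. In characteristic zero,
such a value equals $\beta(r_j)$. In characteristic $\ell$, it equals
$\ell^e\beta(r_j)$, where $\ell^e$ is the largest power of $\ell$ dividing
$n_j$. It follows that the numbers $\beta(r)$ lie in at most two geometric
progressions of ratio at least $2$.

Normalize $\beta$ to have norm $1$. These progressions have $O(\log L)$ terms
in $[1/L,1]$, and $\beta$ takes each value at most twice on the circle. By the
separation hypothesis, only $O(1)$ points of $U$ satisfy $|\beta(r)|<1/L$.
Thus, $|U|\ll\log L$, a contradiction if $C_0$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Suppose that~\eqref{eq:key} fails. Take $O$ and $\Omega$ from
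Lemma~\ref{lem:commute}, and let $\eta>0$ be the measure of $\Omega$. Choose
$L\ge2$ with $\eta L>C_0\log L$. As $T$ is dense in the circle, it contains $L$
points at mutual distances at least $1/L$. By averaging, there is a subset $U$
of at least $\eta L$ of these points such that
$\Theta=\{t\in S:Ut\subseteq\Omega\}$ has positive measure.

Choose $(t,s)\in\Theta^2$ and then $\phi\in O$, at a site $x$, outside the
countably many exceptional null sets. Let $\Gamma$ be the free abelian group on
the symbols
\[
 A_{rt},\quad B_{rt},\quad A_{rs},\quad B_{rs}\qquad(r\in U).
\]
By Lemma~\ref{lem:commute}, $\gamma\phi$ is defined for every
$\gamma\in\Gamma$. It is a function of one of the labels of $\mu_{x,t,s}$. We
view it as an element of the abelian group of unimodular random variables on
this probability space, modulo constants. Define
\[
 \mathfrak I=\Bigl\{\sum_\gamma n_\gamma\gamma\in\Z[\Gamma]:
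 \prod_\gamma(\gamma\gamma'\phi)^{n_\gamma}=1
 \text{ for all }\gamma'\in\Gamma\Bigr\},\qquad R=\Z[\Gamma]/\mathfrak I.
\]
The ideal $\mathfrak I$ is proper because $\phi$ is nonconstant. By the
definition of a relation,
\begin{equation}\label{eq:trinomials}
 1+A_{rt}+B_{rt}=1+A_{rs}+B_{rs}=0\quad\text{in }R\qquad(r\in U).
\end{equation}

Map $\Gamma$ to $\Qi^4$ by sending the four symbols indexed by $r$ to $r$ times
the four standard basis vectors. The kernel $\Gamma_0$ does not move sites. Let
$R_0$ be the image of $\Z[\Gamma_0]$ in $R$. Fix $r_0\in U$, and put
$h=A_{r_0t}A_{r_0s}$.

We claim that $R_0[h]$ is a polynomial ring over $R_0$. Suppose that
$\sum_kc_kh^k\in\mathfrak I$ with $c_k\in\Z[\Gamma_0]$. Let $\gamma'\in\Gamma$,
and let $w$ be the site of $\gamma'\phi$. In the product defining
$\mathfrak I$, the term $c_kh^k$ contributes a unimodular function of the label
at $w+kr_0(t+s)$. By (B), these contributions are independent. Their product is
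constant, so each is constant. Since $\gamma'$ is arbitrary, every $c_k$ lies
in $\mathfrak I$. This proves the claim.

Let $\mathfrak p$ be a minimal prime of $R_0$. Then $\mathfrak p[h]$ is a
minimal prime of $R_0[h]$. Choose a prime $\mathfrak P$ of $R$ disjoint from
the multiplicative set $R_0[h]\setminus\mathfrak p[h]$. By minimality,
$\mathfrak P\cap R_0[h]=\mathfrak p[h]$. Let $K$ and $K_0$ be the fraction
fields of $R/\mathfrak P$ and $R_0/\mathfrak p$. The image of $h$ in $K$ is
transcendental over $K_0$. On the other hand, \eqref{eq:trinomials} and
Lemma~\ref{lem:trinomial} show that the images of $A_{r_0t}$ and $A_{r_0s}$ are
algebraic over $K_0$. This contradiction proves~\eqref{eq:key} and the
proposition.
\end{proof}

\section{Proofs of Theorems~\ref{thm:density}, \ref{thm:lower},
and~\ref{thm:count}}
We use the inverse theorem for the Gowers norms in the following form, due to
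Szegedy~\cite{szegedy1,szegedy2}; see~\cite{gtz} for the formulation with
nilsequences. On the ultraproduct $G$ there are translation-invariant
$\sigma$-algebras $\cF_1\subseteq\cF_2\subseteq\cdots$ with three properties.
\begin{itemize}
\item The $\sigma$-algebra $\cF_1$ is generated by the \emph{linear phases},
that is, the ultralimits of additive characters.
\item A bounded function $f$ has $\|f\|_{U^{k+1}}=0$ if and only if
$\E(f\mid\cF_k)=0$.
\item For $k\ge2$, the space $L^2(\cF_k)$ is the closed span of the
\emph{characters of order $k$}. These are the unimodular $\cF_k$-measurable
functions $f$ such that $\partial_hf$ is $\cF_{k-1}$-measurable for every $h$.
\end{itemize}
The main work lies in the case $k=2$, where we must handle bracket quadratic
phases, to which~\eqref{eq:weil} does not apply.

\subsection{Linear and quadratic frequencies}

\begin{lemma}\label{lem:weights}
Let $T$ act on a probability space by measure-preserving maps. Let
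$(\chi_\xi)_{\xi\in\Qi}$ be an orthonormal family of unimodular functions with
$\chi_\xi\chi_{\xi'}=\chi_{\xi+\xi'}$ and $\chi_\xi\circ r=\chi_{r\xi}$. Let
$\Psi$ be a unimodular function such that, for $r_1,\dots,r_n\in T$, the
product $\prod_j\Psi\circ r_j$ depends only on $n$ and $\sum_jr_j^2$. Then
$\E\,\Psi\chi_1=0$.
\end{lemma}

\begin{proof}
Otherwise, the projection of $\Psi\chi_1$ onto the $T$-invariant functions has
absolute value at least $2\delta$ on an invariant set $D$ of measure $\eta$,
for some $\delta,\eta>0$. This projection lies in the closed convex hull of the
functions $(\Psi\chi_1)\circ r$. Choose a finitely supported random element
$r\in T$ such that
\[
 W=\E_r\,(\Psi\circ r)\chi_r
\]
is within $\delta\sqrt{\eta/20}$ of the projection in $L^2$.

Let $\ell=\pi\bar\pi$ be a prime congruent to $1$ modulo $4$ that is large in
terms of $\delta$ and divides none of the denominators of $r$. Every class in
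$(\Z[\iota]/\pi^2)^\times\cong(\Z/\ell^2\Z)^\times$ is represented by an
element $z/\bar z$ of $T$ with $z\equiv1\pmod{\bar\pi^2}$. Multiply $r$ by an
independent, uniformly chosen representative. This preserves the
approximation and makes $r$ uniform among the units modulo $\pi^2$. If $r'$ is
an independent copy of $r$, then the pair
\begin{equation}\label{eq:digits}
 \bigl(r+r'\bmod\pi,\quad r^2+r'^2\bmod\pi^2\bigr)
\end{equation}
takes any given value with probability at most $4\ell^{-3}$. Indeed, there are
at most two choices of $(r,r')$ modulo $\pi$, and each has $\ell$ admissible
lifts modulo $\pi^2$.

Put $\rho=\pi/\bar\pi\in T$, and let $n$ be large. The subset of $D$ on which
$|W|<\delta$ has measure at most $\eta/20$. By Markov's inequality, on at least
half of $D$ we have $|W\circ\rho^j|\ge\delta$ for at least $9n/10$ indices
$j\in\{0,\dots,n-1\}$. Hence some set $J$ of at least $9n/10$ indices satisfies
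\begin{equation}\label{eq:below}
 \Bigl\|\prod_{j\in J}(W\circ\rho^j)^2\Bigr\|_1\ge\eta\,2^{-n-1}\delta^{2n}.
\end{equation}
Take independent copies $r_j,r_j'$ of $r$, and let $P(\xi,w)$ be the joint
distribution of
\[
 \xi=\sum_{j\in J}\rho^j(r_j+r_j'),\qquad
 w=\sum_{j\in J}\rho^{2j}(r_j^2+r_j'^2).
\]
The product in~\eqref{eq:below} equals
$\sum_w\Psi_w\sum_\xi P(\xi,w)\chi_\xi$ for certain unimodular functions
$\Psi_w$. Given $\xi$, $w$, and the terms with index less than $j$, the
value~\eqref{eq:digits} for $(r_j,r_j')$ is determined. Therefore,
$\max P\le(4\ell^{-3})^{9n/10}$. Also, $|w|\le2n$ and
$d\bar\pi^{2n}w\in\Z[\iota]$ for a positive integer $d$ independent of $n$. So
$w$ takes $O_d(n^2\ell^{2n})$ values. By orthonormality and Cauchy--Schwarz,
the norm in~\eqref{eq:below} is at most
\[
 \sum_w\Bigl(\sum_\xi P(\xi,w)^2\Bigr)^{1/2}
 \ll_d n\ell^n(\max P)^{1/2}\le n\bigl(2\ell^{-7/20}\bigr)^n.
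\]
If $2\ell^{-7/20}<\delta^2/2$, this contradicts~\eqref{eq:below} as
$n\to\infty$.
\end{proof}

\subsection{Characters of order two}
On any power of $G$, call a function \emph{Kronecker} if it is measurable with
respect to the linear phases. For unimodular functions, write $f\sim f'$ if
$f\overline{f'}$ is Kronecker. We will use the following dichotomy.
\begin{enumerate}[label=\textup{(\Alph*)},start=4]
\item Let $\cF$ be a translation-invariant $\sigma$-algebra, and let $f$ be
unimodular with every $\partial_hf$ measurable with respect to $\cF$. Then
either $f$ is $\cF$-measurable or $\E(f\mid\cF)=0$.
\end{enumerate}
Indeed, $\bar f\,\E(f\mid\cF)$ is invariant under all translations, so it is
constant.

\begin{lemma}\label{lem:symbol}
Let $f$ be a unimodular function on $G$ with $\partial_hf\sim1$ for all $h$.
\begin{enumerate}
\item We have $\partial^3f\sim1$ on $G^4$.
\item If $\partial^2f\sim1$ on $G^3$, then $f\sim1$.
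\item For $r_1,\dots,r_n\in T$, the $\sim$-class of $\prod_jf(r_jx)$ depends
only on $n$ and $\sum_jr_j^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): Every translate of $\partial^3f$ is equivalent to $\partial^3f$, and
$\E\,\partial^3f=\E_h\|\partial_hf\|_{U^2}^4>0$. Now apply (D).

(ii): The function $\partial^2f$ correlates with a linear phase on $G^3$. This
phase is a product of phases in $x$, $x+h_1$, and $x+h_2$. The
Gowers--Cauchy--Schwarz inequality gives $\|f\|_{U^2}>0$, and (D) applies.

(iii): For a linear form $M$ on a power of $G$ with coefficients in $\Qi$, let
$\psi(M)$ be the class of $f\circ M$, written additively. By (i), the function
$\partial^3f$ is an $L^2$ limit of linear combinations of linear phases. Given
forms $M_0,\dots,M_3$, Fubini's theorem therefore shows that
\[
 y\longmapsto\partial^3f\bigl(a+(M_0y,\dots,M_3y)\bigr)
\]
is Kronecker for almost every $a\in G^4$. Translating $f$ does not change its
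class, so all third differences of $\psi$ vanish. Since $\psi(0)=0$ and the
domain of $\psi$ is a vector space over $\mathbb Q$, we can write
\[
 \psi(M)=B(M,M)+L(M)
\]
with $B$ symmetric and biadditive, and $L$ additive. For
$f_-(x)=f(x)\overline{f(-x)}$, the class of $f_-\circ M$ is $L(2M)$. Hence
$\partial^2f_-\sim1$. By (ii), $f_-\sim1$, so $L=0$. Finally, for
$r=a+b\iota$, the class $B(r,r)$ of $f(rx)$ is an additive function of
$(a^2,ab,b^2)\in\mathbb Q^3$. It is therefore an additive function of
$(r^2,r\bar r)$.
\end{proof}

\begin{lemma}\label{lem:quadratic}
Let $f_0,f_1,f_2$ be characters of order two with
$\Lambda(f_0,f_1,f_2)\ne0$. Then $f_i\sim e_p(q_i)$ for each $i$, where $q_i$
is an ultralimit of quadratic forms on $\Fp^2$.
\end{lemma}

\begin{proof}
Put $V=G^2$ and $\Sigma=G\times S$. The function
$F(x,t)=\prod_if_i(x+v_it)$ is defined almost everywhere on both spaces.
By~\eqref{eq:weil}, the linear phases of $V$ remain orthonormal on $\Sigma$.
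This identifies the Kronecker functions on $V$ with the functions on $\Sigma$
that are measurable with respect to these phases. The identification respects
products, integrals, and the action $(x,t)\mapsto(rx,rt)$ of $T$. For a
Kronecker function $k$ on $G$, it matches $k(x+v_it)$ on $V$ with the same
expression on $\Sigma$. Let $\kappa$ be the conditional expectation of
$F|_\Sigma$ onto the linear phases, regarded as a function on $V$. By
hypothesis, $\kappa\ne0$.

Take a uniform cube $y_\omega=y+\omega_1h_1+\omega_2h_2+\omega_3h_3$ in $V$,
where $\omega\in\{0,1\}^3$. Attach to each vertex a point $y'_\omega\in\Sigma$
by the relatively independent joining over the Kronecker functions. Thus, the
eight new points are independent given the cube, each Kronecker function has
equal values at $y_\omega$ and $y_\omega'$, and the conditional mean of
$F(y_\omega')$ is $\kappa(y_\omega)$. (Only countably many functions are needed
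at a time, so the joining can be formed on standard Borel factors.) The group
$T$ acts diagonally. Define
\[
 \Psi=\prod_\omega\Bigl(F(y_\omega')\overline{F(y_\omega)}\Bigr)^{(-1)^{|\omega|}}.
\]
Suppose that two tuples $(r_j)$ and $(r_j')$ in $T$ have the same length and
the same sum of squares. By Lemma~\ref{lem:symbol}(iii), the function
$\prod_j(F\circ r_j)\overline{(F\circ r_j')}$ is a product of Kronecker
functions of the three points $x+v_it$. It therefore has equal values at
$y_\omega$ and $y_\omega'$. So $\Psi$ satisfies the hypothesis of
Lemma~\ref{lem:weights}.

For a nontrivial linear phase $\chi$ on the space $V^4$ of cubes, apply that
lemma with $\chi_\xi=\chi(\xi\,\cdot)$. We conclude that
\[
 \E\bigl(\Psi\mid y,h_1,h_2,h_3\bigr)=\partial^3(\kappa\bar F)
\]
is orthogonal to all nontrivial linear phases. By Lemma~\ref{lem:symbol}(i),
it is also Kronecker. It is therefore the constant
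$\|\kappa\bar F\|_{U^3}^8$. Its absolute value $\partial^3|\kappa|$ has
positive mean, so this constant is positive. Hence $\kappa\ne0$ almost
everywhere, and the unimodular function $F\bar\kappa/|\kappa|$ has $U^3$
norm~$1$.

On a finite abelian group, a $1$-bounded function with $U^3$ norm $1-o(1)$ is
within $o(1)$ in $L^1$ of a polynomial phase of degree at most
two~\cite[Theorem~1.1]{et}. Thus, $F\sim e_p(q)$ on $V$ for a quadratic form
$q$.

Let $\{i,j,k\}=\{0,1,2\}$. Differencing $F$ in the directions $(-v_ja,a)$ and
$(-v_ka',a')$ removes $f_j$ and $f_k$. Since $v_i-v_j$ and $v_i-v_k$ are units,
we obtain $\partial^2f_i\sim e_p(b(h_1,h_2))$ on $G^3$ for a bilinear form $b$.
The left side is symmetric in $h_1,h_2$, and the phase of a nonzero quadratic
form is orthogonal to all linear phases. So $b$ is symmetric. Apply
Lemma~\ref{lem:symbol}(ii) to $f_i(x)e_p(-b(x,x)/2)$ to finish the proof.
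\end{proof}

\subsection{The asymptotic formula}\label{sec:count}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
It suffices to show that $\Lambda=\Lambda^*$ for bounded functions on the
ultraproduct. Both forms are $L^2$-continuous in each argument when the other
two are bounded. By Fourier expansion,
$|\Lambda^*(f_0,f_1,f_2)|\le\min_i\|f_i\|_{U^2}$ when $|f_i|\le1$. Together
with~\eqref{eq:key}, this shows that both forms vanish when one argument is
orthogonal to every $\cF_k$. It remains to prove, by induction on $k$, that
they agree on $\cF_k$-measurable functions. For $k=1$, we may take the $f_i$ to
be linear phases and use~\eqref{eq:weil}. For $k\ge2$, we may take them to be
characters of order $k$.

\emph{The case $k=2$.} If $\Lambda^*(f_0,f_1,f_2)\ne0$, then every $f_i$ is
Kronecker by (D), and we are done. By Lemma~\ref{lem:quadratic}, it remains to
show that $\Lambda$ vanishes when $f_i\sim e_p(q_i)$ and the forms $q_i$ are
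not all zero. Expanding the Kronecker factors, we reduce to the average over
$G\times S$ of $e_p(P)$, where
\[
 P(x,t)=\sum_iq_i(x+v_it)+(\text{a linear form}).
\]
If $P$ has degree two in $x$, this average vanishes by the bound for Gauss
sums. If $P$ has degree one in $x$, the average over $x$ vanishes for all but
at most two $t\in S$. If $P$ depends only on $t$, then~\eqref{eq:weil} applies
unless
\begin{equation}\label{eq:exception}
 \sum_iq_i(x+v_it)=c\,t\bar t
\end{equation}
for some $c$. Write $q_i(z)=a_iz^2+\bar a_i\bar z^2+b_iz\bar z$ with $a_i\in G$
and $b_i\in\Fp$. Comparing coefficients in~\eqref{eq:exception} gives
\[
 \sum a_i=\sum a_iv_i=\sum a_iv_i^2=0,\qquad \sum b_i=\sum b_iv_i=0.
\]
The Vandermonde determinant of the $v_i$ is a unit, so all $a_i$ vanish. The
$v_i$ are not collinear, so all $b_i$ vanish. This contradicts our assumption
on the $q_i$.

\emph{The case $k\ge3$.} If every $f_i$ has positive $U^3$ norm, then (D) shows
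that every $f_i$ is $\cF_{k-1}$-measurable, and the induction hypothesis
applies. Otherwise, $\|f_i\|_{U^3}=0$ for some $i$, and so
$\Lambda^*(f_0,f_1,f_2)=0$. The derivatives $\partial_hf_j$ are
$\cF_{k-1}$-measurable. Cauchy--Schwarz in $t$ and the induction hypothesis
give
\begin{align*}
 |\Lambda(f_0,f_1,f_2)|^2
 &\le\E_h\,\Lambda(\partial_hf_0,\partial_hf_1,\partial_hf_2)
 =\E_h\,\Lambda^*(\partial_hf_0,\partial_hf_1,\partial_hf_2)\\
 &\le\E_h\|\partial_hf_i\|_{U^2}\le\|f_i\|_{U^3}^2=0.
\end{align*}
This completes the induction.
\end{proof}

\subsection{The upper and lower bounds}
We now return to the finite ring $G=\Fp[\iota]$.

\begin{proof}[Proof of Theorem~\ref{thm:density}]
The quantity $p^4\Lambda^*(1_E,1_E,1_E)$ is the number of solutions of
\[
 y_0+y_1+y_2=0,\qquad y_0\in(\lambda-1)E,\quad y_1\in-\lambda E,\quad y_2\in E.
\]
Green's arithmetic removal lemma~\cite[Theorem~1.5]{green} states that if three
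subsets of an abelian group of order $N$ have $o(N^2)$ such solutions, then
deleting $o(N)$ elements from each destroys all solutions. Here the $|E|$
solutions $((\lambda-1)x,-\lambda x,x)$ with $x\in E$ differ from one another
in every coordinate, so at least $\alpha p^2$ deletions are needed. Hence
$\Lambda^*(1_E,1_E,1_E)\ge c'(\alpha)>0$, independently of $\lambda$. By
Theorem~\ref{thm:count}, $\Lambda(1_E,1_E,1_E)\ge c'(\alpha)/2$ for large $p$.
Distinct pairs $(x,t)\in G\times S$ give distinct ordered copies of $\Delta$,
and the theorem follows.
\end{proof}

For the lower bound, we choose $\lambda$ to be the reduction of a real
algebraic number, so that Behrend's sphere construction~\cite{behrend} becomes
available.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that $p$ is large. The congruent copies of
$\Delta=(0,1,\lambda)$ are the triples $(x,x+t,x+\lambda t)$ and
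$(x,x+t,x+\bar\lambda t)$ with $t\in S$.

\emph{The case $p\equiv1\pmod4$.} Here $G\cong\Fp\times\Fp$, and conjugation
exchanges the factors. Take $\lambda=(2,-1)$, which gives a nondegenerate
triangle. The first coordinates of any copy form a nonconstant three-term
progression. Behrend's construction gives a progression-free set
$B\subseteq\Fp$ with $|B|\ge p\exp(-O(\sqrt{\log p}\,))$, and we take
$E=B\times\Fp$.

\emph{The case $p\equiv3\pmod4$.} Here $G=\mathbb F_{p^2}$. Since $4\mid p+1$,
the polynomial $X^4-2$ has four roots in $G$. They are not all in $\Fp$, as
$\iota\notin\Fp$. Let $\lambda$ be a root outside $\Fp$, and let
$\theta=2^{1/4}\in\mathbb R$. The homomorphism $\varphi:\Z[\theta]\to G$ with
$\varphi(\theta)=\lambda$ is onto. Every nonzero element of its kernel has norm
divisible by $p^2$. Such an element therefore has a coordinate of absolute
value at least $c\sqrt p$ in the basis $1,\theta,\theta^2,\theta^3$, where
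$c>0$ is absolute.

Put $n=\lfloor\sqrt{\log p}\rfloor$ and $M=\lfloor(c\sqrt p)^{1/n}\rfloor$. Let
$D\subseteq\Z[\theta]$ consist of the elements with all coordinates in
$[0,M/10)$. For $y\in D^n$, the sum $\sum_jy_j^2\in\Z[\theta]$ takes
$O(n^4M^8)$ values. Let $Y\subseteq D^n$ be a largest level set of this sum,
and define
\[
 A=\Bigl\{\varphi\Bigl(\sum_{j=0}^{n-1}y_jM^j\Bigr):y\in Y\Bigr\}.
\]
Since $M^n\le c\sqrt p$, distinct vectors give distinct elements of $A$. Hence
\[
 |A|\gg(M/10)^{4n}n^{-4}M^{-8}\ge p^2\exp\bigl(-O(\sqrt{\log p}\,)\bigr).
\]
Suppose that $y,y',y''\in Y$ give a triple of the form $(x,x+t,x+\lambda t)$.
The elements $d_j=y_j''-y_j-\theta(y_j'-y_j)$ have coordinates of absolute
value less than $3M/10$. The sum $\sum_jd_jM^j$ lies in $\ker\varphi$ and has
coordinates of absolute value less than $M^n$, so it is zero. Reducing
successively modulo $M$, we find that every $d_j$ is zero. Thus,
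$y''=(1-\theta)y+\theta y'$ in $\mathbb R^n$. These three vectors have the same
Euclidean length, so they coincide and $t=0$.

By conjugation, $\bar A$ contains no triple $(x,x+t,x+\bar\lambda t)$ with
$t\ne0$. For some $z\in G$, the set $E=A\cap(\bar A+z)$ has at least
$|A|^2/p^2$ elements. It contains no congruent copy of $\Delta$, which
completes the proof.
\end{proof}

\end{document}
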